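\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\fl}[1]{\lfloor{#1}\rfloor}

\begin{document}

\title[Classification of stationary directed polymers]{Existence and classification of stationary\\ directed polymers on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stationary nearest-neighbor directed polymer models on $\Z^2$ with integrable i.i.d.\ weights and integrable correctors. If the limiting free energy is infinite, there are none. If it is finite, then for each $\alpha$ larger than the mean weight there is exactly one ergodic corrector distribution with horizontal mean $\alpha$. This distribution is a factor of the weights, and every corrector distribution is a mixture of these. The main step is a proof that the limiting free energy is differentiable whenever it is finite. The same proof applies to the shape function of last-passage percolation.
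\end{abstract}
\maketitle

\section{Introduction}

A {\sl directed polymer} is a random up-right lattice path whose law is tilted by the sum of the random weights it visits. The model goes back to Huse and Henley \cite{HH}; see \cite{Com} for an overview. In the plane it is expected to lie in the Kardar--Parisi--Zhang class. The scaling theory that predicts its non-universal constants assumes that the ergodic stationary versions of the model form a one-parameter family, indexed by their mean slope \cite{Spo}. For the log-gamma polymer such a family is explicit \cite{Sep}. For general weights no formula is available.

Janjigian and Rassoul-Agha \cite{JR} studied this problem through distributions of {\sl correctors}. For integrable i.i.d.\ weights they showed that at most one ergodic, future-independent corrector distribution has a given mean. For weights with $p>2$ moments they also showed that ergodicity holds when the mean vector is an extreme point of the superdifferential of the free energy. Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS1} went further. For weights with $p>2$ moments, and for certain dependent weights, they proved that these correctors are functions of the weights and are almost surely unique. Neither paper shows that every mean is attained by an ergodic model, because a corner of the free energy could leave out a whole interval of means. For this reason the classification in \cite[Corollary 3.6]{JR} assumes that the free energy is differentiable, which is stated there as a conjecture. The same obstacle arises for fixed points of queues \cite{MP}.

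In continuous space, differentiability can be obtained from the shear invariance of the environment \cite{BD}. On the lattice, progress for general weights is very recent and has been at zero temperature. A manuscript of OpenAI \cite{OAI} treats planar first-passage percolation with gamma weights. That argument is adapted in \cite{JRS2} to last-passage percolation with general weights, assuming more than four moments of the positive part and more than one moment of the negative part.\smallskip

In this paper we prove that the polymer free energy is differentiable for every integrable weight distribution for which it is finite. We then deduce the full classification of stationary polymers under the same hypothesis, which is also necessary. By the work of Baslingker, Spivak, and Vir\'ag \cite{BSV1}, finiteness amounts to the convergence of an explicit tail integral. Our proof also covers zero temperature, where it replaces the moment assumptions of \cite{JRS2} by this condition.

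The idea is as follows. A corner in direction $\xi$ makes a sideways move of size $w$ cost order $w$. On the other hand, after a suitable linear tilt, a slow drift to one side is almost free. A path can use this drift to choose among many independent boxes of width $w$ parallel to $\xi$, so these boxes can only rarely offer a gain of order $w$. We choose their length so that a lengthwise crossing typically loses order $w$. Then all paths lose at a linear rate, which is impossible. Thin boxes, a characteristic length, and a count of coarse-grained paths are also the ingredients of \cite{OAI,JRS2}. We reach the optimal hypothesis by using the choice among boxes to control the entire tail of the gain in a box, through the same integral that controls greedy lattice paths \cite{BSV2}. No change of measure or concentration inequality is needed.\smallskip

Section \ref{sec:setting} describes the model and Section \ref{sec:results} states the results. Section \ref{sec:prelims} contains two estimates on maximal path weights, and Section \ref{sec:select} treats an auxiliary selection problem. Differentiability is proved in Section \ref{sec:diff} and the classification in Section \ref{sec:class}.

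\section{Setting}\label{sec:setting}

\subsection{Random polymer measures}
Throughout, the weights $\{\w_x:x\in\Z^2\}$ are i.i.d.\ under a probability measure $\P_0$ on $\Omega_0=\R^{\Z^2}$, with $\E_0|\w_0|<\infty$ and mean $\mu$. Paths take steps $e_1$ and $e_2$. The weight $\w(\pi)$ of a path $\pi$ is the sum of $\w_x$ over its vertices, the first one excluded. For $u\le v$ set
\[Z_{u,v}=\sum_{\pi:u\to v}e^{\w(\pi)}\qquad\text{and}\qquad G_{u,v}=\max_{\pi:u\to v}\w(\pi).\]
The polymer measure gives $\pi$ probability $e^{\w(\pi)}/Z_{u,v}$. The last-passage time $G_{u,v}$ is the zero-temperature counterpart of $\log Z_{u,v}$.

\subsection{Corrector distributions}
Let $\Omega=\R^{\Z^2}\times\R^{\Z^2\times\Z^2}$, with coordinates $\w_x$ and $B(x,y)$. The shift $T_z$ adds $z$ to all indices. We call a probability measure $\P$ on $\Omega$ a {\sl corrector distribution} if it is invariant under all shifts, its $\Omega_0$-marginal is $\P_0$, each $B(x,y)$ is integrable, and almost surely, for all $x,y,z\in\Z^2$,
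\begin{equation}\label{corr}
B(x,y)+B(y,z)=B(x,z)\qquad\text{and}\qquad e^{-B(x-e_1,x)}+e^{-B(x-e_2,x)}=e^{-\w_x}.
\end{equation}
The associated stationary polymer steps from $x$ to $x-e_i$ with probability $e^{\w_x-B(x-e_i,x)}$. The {\sl mean vector} of $\P$ is $\bfm_\P=(\E B(0,e_1),\E B(0,e_2))$.

We say $\P$ is {\sl future-independent} if, for each bi-infinite down-right path $\mathbf y$, the family $\{B(x,y):x,y\le v\text{ for some }v\in\mathbf y\}$ is independent of $\{\w_z:z\not\le v\text{ for all }v\in\mathbf y\}$. This property is assumed in \cite{JR}. Here it will be a conclusion.

\subsection{The limiting free energy}
Let $f(x)=\E_0\log Z_{0,x}$ for $x\in\Z_+^2$. The function $f(x)-\mu|x|_1$ is superadditive, nonnegative, and nondecreasing. By Fekete's lemma, the limit
\[\Lambda(\xi)=\lim_{n\to\infty}n^{-1}f(\fl{n\xi}),\qquad\xi\in(0,\infty)^2,\]
exists, and it is either infinite everywhere or finite everywhere. In the second case $\Lambda$ is concave and $1$-homogeneous, $f\le\Lambda$ on $\N^2$, and monotonicity gives
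\begin{equation}\label{unif}
f(x)=\Lambda(x)+o(|x|)\quad\text{uniformly on closed subcones of the open quadrant.}
\end{equation}
Replacing $\log Z$ by $G$ defines the shape function $\Lambda_\infty$, which has the same properties. Note that $0\le\Lambda(\xi)-\Lambda_\infty(\xi)\le|\xi|_1\log2$ when either is finite.

For a real random variable $Y$ define
\[J(Y)=\int_0^\infty s^{1/3}P(Y>s)^{2/3}\,ds.\]
The free energy is finite if and only if $J(\w_0)<\infty$; see \cite[Theorem 1]{BSV1} and Lemma \ref{lm:finite} below. This holds if $\w_0^+$ has $p>2$ moments. For a tail of order $s^{-2}(\log s)^{-\beta}$ it holds exactly when $\beta>3/2$.

\section{Main results}\label{sec:results}

The first result describes all corrector distributions, for every integrable weight distribution.

\begin{theorem}\label{thm:class}
Let the weights be i.i.d.\ and integrable. If $J(\w_0)=\infty$, there is no corrector distribution. If $J(\w_0)<\infty$, there are corrector distributions $\P^\alpha$, $\alpha\in(\mu,\infty)$, with the following properties.
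\begin{enumerate}[label={\rm(\alph*)}]
\item $\P^\alpha$ is future-independent and $\bfm_{\P^\alpha}\cdot e_1=\alpha$.
\item Under $\P^\alpha$, the corrector $B$ is almost surely a measurable function of the weights. In particular, $\P^\alpha$ is mixing under $T_z$ for every $z\ne0$.
\item Every corrector distribution equals $\int\P^\alpha\,\nu(d\alpha)$ for a unique probability measure $\nu$ on $(\mu,\infty)$. In particular, every corrector distribution is future-independent.
\end{enumerate}
\end{theorem}

For weights with $p>2$ moments, and for means that come from extreme points of the superdifferential, existence, uniqueness, and (b) are known from \cite{JR2,JR,JRS1}. What is new is that every $\alpha>\mu$ occurs and that the moment condition is the optimal one. Both rest on the second result.

\begin{theorem}\label{thm:diff}
Let the weights be i.i.d.\ and integrable, with $J(\w_0)<\infty$. Then $\Lambda$ and $\Lambda_\infty$ are continuously differentiable on $(0,\infty)^2$.
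\end{theorem}

As a consequence, ``at most one'' in \cite[Theorem 3.1]{JR} becomes ``exactly one'', and the sufficient condition for ergodicity in \cite[Theorem 3.5]{JR} becomes an equivalence.

\begin{corollary}\label{cor:main}
Assume $J(\w_0)<\infty$. For each $i\in\{1,2\}$ and $\alpha>\mu$ there is exactly one $T_{e_i}$-ergodic corrector distribution with $\bfm_\P\cdot e_i=\alpha$. For each $\xi\in(0,\infty)^2$ there is exactly one corrector distribution with $\bfm_\P=\nabla\Lambda(\xi)$. Moreover, the following are equivalent for a corrector distribution $\P$:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\P$ is ergodic under $T_z$ for some $z\ne0$;
\item $\P$ is mixing under $T_z$ for all $z\ne0$;
\item $\bfm_\P=\nabla\Lambda(\xi)$ for some $\xi\in(0,\infty)^2$.
\end{enumerate}
\end{corollary}

We do not prove that $\Lambda$ is strictly concave. Thus we do not rule out that two different directions $\xi$ give the same distribution. The parametrization by $\alpha$ is one-to-one regardless.

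\section{Preliminaries}\label{sec:prelims}

In this section $c_0$, $C_0$, $C_1$, and $C$ are positive universal constants. For $a>0$,
\begin{equation}\label{Jprop}
J(aY)=a^{4/3}J(Y)\qquad\text{and}\qquad J(X+Y)\le2^{4/3}\bigl(J(X)+J(Y)\bigr).
\end{equation}
Put $q_k=P(2^k\le Y<2^{k+1})$ and $\kappa_k=4^kq_k$. We have $P(Y>s)\ge q_k$ for $s<2^k$, and $P(Y>s)^{2/3}\le\sum_{j\ge k}q_j^{2/3}$ for $s\ge2^k$. Hence
\begin{equation}\label{Jsum}
C^{-1}J(Y)\le\sum_{k\in\Z}\kappa_k^{2/3}\le CJ(Y).
\end{equation}

Let $\{Y_x:x\in\Z^2\}$ be i.i.d.\ copies of an integrable $Y\ge0$. Let $\gamma(Y)\in[0,\infty]$ be the value of $\Lambda_\infty(1/2,1/2)$ for these weights. The next two lemmas are due in substance to Baslingker, Spivak, and Vir\'ag \cite{BSV1,BSV2}, as is the method of inserting points one scale at a time. We include short proofs of the versions we need.

\begin{lemma}\label{lm:lower}
$\gamma(Y)\ge c_0J(Y)^{3/4}$.
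\end{lemma}

\begin{proof}
Fix a finite set of indices $k$ with $q_k>0$, and let $\Sigma$ be the sum of $\kappa_k^{2/3}$ over this set. Take independent planar Poisson processes $\Pi_k$ of intensity $q_k$, whose points have mass $2^k$. The largest mass in a unit square is stochastically dominated by $Y$. So we may assume that $Y_x$ is at least as large as each mass in $x+(-1,0]^2$.

Use coordinates $(t,y)=(x_1+x_2,x_1-x_2)/\sqrt2$. A {\sl chain} between two points is a list of Poisson points such that the increments between consecutive points, endpoints included, satisfy $|y|\le t$ and $t\ge\sqrt2$. The empty list is always a chain. The points of a chain from $0$ to $(N,N)$ lie in distinct unit squares, and some lattice path from $0$ to $(N,N)$ visits all the corresponding sites.

Let $\Phi_k(t,v)$ be the expected maximal mass of a chain with displacement $(t,vt)$ that uses only indices $\le k$. Set
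\[\delta_k=\tfrac14\kappa_k^{1/3}\Sigma^{-1/2},\qquad\ell_k=(2\delta_kq_k)^{-1/2}\ge\sqrt2,\qquad g_k=(1-\delta_k^2)g_{k'}+\frac{2^k}{24\ell_k},\]
where $k'$ is the index preceding $k$, and $g_{k'}=\Phi_{k'}=0$ if there is none. We show by induction that
\begin{equation}\label{ind}
\Phi_k(t,v)\ge g_kt(1-v^2)-2^k\qquad\text{for }t>0,\ |v|\le1.
\end{equation}

Let $\rho=1-|v|$ and mark off $\fl{t/(3\ell_k)}$ consecutive time intervals of length $3\ell_k$. Over the middle third of each, consider the points within distance $\delta_k\rho\ell_k$, in the $y$ coordinate, of the chord. If $\Pi_k$ has a point there, choose one. The number $m$ of chosen points satisfies
\[Em=\fl{t/(3\ell_k)}(1-e^{-\rho})\ge\frac{t(1-v^2)}{12\ell_k}-\frac12.\]
The polygon through them has $m+1$ sides, whose durations $t_j$ and slopes $v_j$ satisfy $|v_j-v|\le\delta_k\rho$. Thus $|v_j|\le1$ and
\[\sum_jt_j(1-v_j^2)=t(1-v^2)-\sum_jt_j(v_j-v)^2\ge(1-\delta_k^2)t(1-v^2).\]
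Applying the induction hypothesis to each side gives
\[\Phi_k(t,v)\ge2^kEm-2^{k-1}(Em+1)+g_{k'}(1-\delta_k^2)t(1-v^2),\]
which implies \eqref{ind}.

Since $\sum\delta_k^2=1/16$ and $2^k/\ell_k=2^{-1/2}\kappa_k^{2/3}\Sigma^{-1/4}$, the last $g_k$ is at least $\Sigma^{3/4}/40$. Take $v=0$, let $t\to\infty$, enlarge the index set, and use \eqref{Jsum}.
\end{proof}

The upper bound must allow paths that are not directed. Let $N_L$ be the maximum of $\sum_iY_{x_i}$ over all lists of distinct sites $x_1,\dots,x_m$ with $|x_1|+\sum_{i\ge2}|x_i-x_{i-1}|\le L$, where $|\cdot|$ is the Euclidean norm.

\begin{lemma}\label{lm:upper}
If $a>0$ and $J(Y)\le a^{4/3}$, then $P(N_L>C_0aL)\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By scaling, it suffices to show that $P(N_L>30L)\to0$ when $\sum\kappa_k^{2/3}\le1/C_1$, for a large $C_1$. Finiteness of $J(Y)$ gives $s^2P(Y>s)\to0$. So we can choose $K=K(L)$ with $2^K=o(L)$ such that, with probability tending to one, all weights within distance $L$ of the origin are less than $2^{K+1}$. Sites with weight less than $1$ contribute at most $L+1$, and we delete them from the list.

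Say that $x$ has {\sl class} $j$ if $2^j\le Y_x<2^{j+1}$. Classes with $q_j=0$ are ignored. Given a list, let $n_j$ be the number of its sites of class $\ge j$. Let $L_j$ be the length of the closed polygon that starts at $0$, visits those sites in order, and returns to $0$. For $0\le k\le j\le K$ put $\beta_{jk}=C_12^{2(j-k)/3-j}\kappa_j^{2/3}\le1$, and define
\[\Sigma_k=\sum\exp\Bigl\{n_k-\sum_{j=k}^K\bigl(2^{-j}(L_j-L_{j+1})+\beta_{jk}L_j\bigr)\Bigr\}.\]
The outer sum is over all finite lists of distinct sites of $\Z^2$ with classes in $[k,K]$. The empty list shows that $\Sigma_k\ge1$. We claim that $E\Sigma_k\le2$.

For a unit vector $u$ let $\phi(x)=2^{-j}(|x|-u\cdot x)+\beta_{jk}|x|\ge0$. This function is $3$-Lipschitz, so comparison with an integral in polar coordinates gives
\[q_j\sum_{x\in\Z^2}e^{-\phi(x)}\le Cq_j\int_{-\pi}^\pi\frac{d\theta}{(2^{-j}(1-\cos\theta)+\beta_{jk})^2}\le Cq_j2^{j/2}\beta_{jk}^{-3/2}\le\frac{2^{k-j}}{20}=:\e_j\]
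if $C_1$ is large. Define the deterministic sum
\[W_j(b)=\sum b^{n_j}\prod_{i=j}^Kq_i^{n_i-n_{i+1}}e^{-2^{-i}(L_i-L_{i+1})-\beta_{ik}L_i},\]
over all lists of sites labeled by classes in $[j,K]$, with repetitions allowed. Then $E\Sigma_k\le W_k(e)$ and $W_{K+1}=1$.

Fix the sites of class $>j$. Their polygon has $n_{j+1}+1$ sides. Insert $m$ sites of class $j$ into a side with direction $u$ (any $u$, if the side has length zero). This side then contributes $(bq_j)^m$ times the product of $e^{-\phi}$ over its $m+1$ new increments. Drop the last factor and sum over the other increments and over $m$. The result is at most $(1-b\e_j)^{-1}$. Therefore
\[W_j(b)\le\frac{b'}{b}\,W_{j+1}(b'),\qquad\text{where }\frac1{b'}=\frac1b-\e_j.\]
Since $\sum_j\e_j\le1/10<1/(2e)$, iteration from $b=e$ proves the claim.

For a list that competes in $N_L$ we have $0=L_{K+1}\le\dots\le L_0\le2L$ and
\[n_k\le\log\Sigma_k+\sum_{j=k}^K\bigl(2^{-j}(L_j-L_{j+1})+2L\beta_{jk}\bigr).\]
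Its weight is at most $2\sum_k2^kn_k$. Since $\sum_k\sum_{j\ge k}2^k\beta_{jk}\le5$, this is at most $28L+2\sum_k2^k\log\Sigma_k$. The last sum is nonnegative and has mean at most $2^{K+1}=o(L)$.
\end{proof}

Let $H(\xi)=|\xi|_1\log|\xi|_1-\xi_1\log\xi_1-\xi_2\log\xi_2$ be the exponential growth rate of the number of paths in direction $\xi$. Jensen's inequality gives
\begin{equation}\label{jensen}
\Lambda(\xi)\ge\mu|\xi|_1+H(\xi).
\end{equation}

\begin{lemma}\label{lm:finite}
$\Lambda$ is finite if and only if $J(\w_0)<\infty$. In that case $\Lambda(s,1)\to\mu$ as $s\downarrow0$.
\end{lemma}

\begin{proof}
Choose a path that maximizes the sum of $\w_x^+$. Given all the positive parts, the conditional mean of each $\w_x^-$ is bounded by a constant. So $\Lambda<\infty$ implies $\gamma(\w_0^+)<\infty$, and Lemma \ref{lm:lower} gives $J(\w_0)<\infty$.

Conversely, Lemma \ref{lm:upper} and Kingman's theorem give $\gamma(Y)\le C_0J(Y)^{3/4}$. Write $\w_x=\w_x\wedge b+(\w_x-b)^+$. Bound the second part by its last-passage time. For the first part use Jensen's inequality and $\log\sum e^{s_i}\le\theta^{-1}\log\sum e^{\theta s_i}$, valid for $0<\theta\le1$. This gives
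\begin{equation}\label{annealed}
\Lambda(\xi)\le\theta^{-1}\bigl(|\xi|_1\log\E_0e^{\theta(\w_0\wedge b)}+H(\xi)\bigr)+2C_0|\xi|_1J(\w_0-b)^{3/4}<\infty.
\end{equation}
Take $\xi=(s,1)$ and let $s\downarrow0$, then $\theta\downarrow0$, then $b\to\infty$. Together with \eqref{jensen} this proves the last claim.
\end{proof}

\section{Properties of a selection problem}\label{sec:select}

The polymer plays no role in this section. Let $V$ be an integrable random variable and $\{V_{r,j}:r,j\in\N\}$ an array of independent copies. We select one entry from each row, moving strictly to the right. Call $V$ {\sl $\delta$-tame} if
\begin{equation}\label{tame}
E\Bigl[\max_{1\le j_1<\dots<j_R\le N}\sum_{r=1}^RV_{r,j_r}\Bigr]\le\delta N\qquad\text{for all }1\le R\le N.
\end{equation}
The point of the next lemma is that a tame variable has a small upper tail in the sense of $J$, even if it is usually very negative.

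\begin{lemma}\label{lm:tame}
{\rm(a)} If $V$ is $\delta$-tame, then $P(V>s)\le\delta/s$ for all $s>0$.

{\rm(b)} Given $p,\e>0$ there is $\delta>0$ such that $J(V)\le\e$ for every $\delta$-tame $V$ with $P(V\ge-1)\ge p$.
\end{lemma}

\begin{proof}
In both parts we construct a selection that fits in $N$ columns with probability tending to one as $R\to\infty$. When it does not fit we use $j_r=r$. By integrability, this contributes $o(R)$ to the expectation.

(a) Suppose $\rho=P(V>s)>0$. Let $j_r$ be the first $j>j_{r-1}$ with $V_{r,j}>s$, where $j_0=0$. Then $j_R/R\to1/\rho$. Taking $N=\lceil(1+\e)R/\rho\rceil$ in \eqref{tame} gives $s\le\delta(1+\e)/\rho$ for every $\e>0$.

(b) Let $K$ be an integer with $(1-p)^K\le1/3$, and take $\delta=K^{-2}$. Divide each row into consecutive groups of $2K$ entries. Let $Y_{r,i}$ be the maximum of $V_{r,j}^+$ over the odd columns $j$ of group $i$. Call the group {\sl open} if $V_{r,j}\ge-1$ for one of its even columns. The open groups are independent of the array $Y$.

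For even $R$ choose $i_1,\dots,i_R$ to maximize $\sum_rY_{r,i_r}$, subject to $i_0=0$ and $i_r-i_{r-1}\in\{2,3\}$. This is a last-passage problem, so
\[\liminf_{R\to\infty}R^{-1}E\sum_{r=1}^RY_{r,i_r}\ge\gamma(Y_{1,1}).\]
We follow this sequence as closely as the open groups allow. Let $a_0=0$, and let $a_r$ be the first open group of row $r$ with index at least $i_r\vee(a_{r-1}+1)$. The numbers $\Gamma_r=a_r-i_r\vee(a_{r-1}+1)$ are i.i.d.\ geometric variables, independent of $Y$, with mean at most $1/2$. By induction, $0\le a_r-i_r\le D_r$, where
\[D_0=0,\qquad D_r=(D_{r-1}-1)^++\Gamma_r.\]
The variables $D_r$ increase stochastically in $r$. Hence $0\le ED_{r+1}-ED_r=E\Gamma_1-P(D_r>0)$, and so $P(D_r=0)\ge1/2$.

If $D_r=0$ and $Y_{r,i_r}>0$, select the entry of row $r$ that realizes $Y_{r,i_r}$. Otherwise select an entry $\ge-1$ in group $a_r$. The event $\{\Gamma_1+\dots+\Gamma_R\le R\}$ is independent of $Y$ and has probability tending to one. On it $a_R\le4R$, so the selection fits in $N=8KR$ columns. Thus \eqref{tame} yields $\frac12\gamma(Y_{1,1})-1\le8K\delta\le8$. By Lemma \ref{lm:lower}, $J(Y_{1,1})$ is bounded by a universal constant $C$.

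For $s\ge1/K$, part (a) gives $KP(V>s)\le1$, and therefore $P(Y_{1,1}>s)\ge\frac12KP(V>s)$. Consequently $J(V)\le K^{-4/3}+C(2/K)^{2/3}$, which is less than $\e$ when $K$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm:diff}}\label{sec:diff}

A differentiable concave function is continuously differentiable, so it suffices to exclude corners. We treat $\Lambda$ first and $\Lambda_\infty$ at the end. Write $P$ and $E$ for $\P_0$ and $\E_0$. If the weights are constant, then $\Lambda=\mu|\cdot|_1+H$ is smooth, so we assume they are not.

Suppose $\Lambda$ is not differentiable at $\xi$, where $\xi_1+\xi_2=1$. By homogeneity, $\lambda(s)=\Lambda(\xi+s(e_1-e_2))$ has one-sided derivatives $\lambda'(0\pm)=\ell\mp c$ with $c>0$. Define the {\sl level} $t(x)=x_1+x_2$ and the {\sl position} $y(x)=x_1-\xi_1t(x)$, so that $x=t(x)\xi+y(x)(e_1-e_2)$. A step raises $t$ by one and changes $y$ by $\xi_2$ or $-\xi_1$. Given an integer $a$ and a real $b$, let $z(a,b)$ be the unique site with level $a$ and position in $[b,b+1)$. Set
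\begin{align*}
F(u,v)&=\log Z_{u,v}-\Lambda(\xi)t(v-u)-\ell y(v-u),\\
F_\pm(u,v)&=F(u,v)\pm cy(v-u),\qquad F_*(u,v)=F(u,v)+c|y(v-u)|.
\end{align*}
The functions $F$ and $F_\pm$ are superadditive under concatenation, and $F_*=F_+\vee F_-$. By concavity and $f\le\Lambda$,
\begin{equation}\label{mean}
EF_\pm(u,v)\le0\qquad\text{whenever }v-u\in\N^2.
\end{equation}
Each statement below about $F_+$ has a mirror image for $F_-$, obtained by reversing the sign of $y$. We prove only the former. The scale parameter $w$ is a large integer.

\subsection{Drifting sideways}
The first lemma says that, as measured by $F_+$, a slow drift to the right costs almost nothing.

\begin{lemma}\label{lm:link}
{\rm(a)} For each $\delta>0$ there is $A\in\N$ such that the following holds for all large $w$, with $\Delta=Aw$. Suppose $t(v-u)=\Delta$ and $0\le y(v-u)\le50w$. Then there is a deterministic set of paths from $u$ to $v$, with positions in $[y(u)-w/2,\,y(v)+w/2]$, such that the value $U(u,v)$ of $F_+(u,v)$ computed from these paths alone satisfies $E|U(u,v)|\le\delta w$.

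{\rm(b)} For each $\e>0$, $P\{F(0,z(N,0))<-\e N\}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $\psi(s)=\lambda(s)-\lambda(0)-\lambda'(0+)s$. Choose $A>100/\xi_2$ such that $\psi(s)\ge-\delta s/200$ for $0\le s\le50/A$. By \eqref{unif} there is $L$ such that, for all these $s$,
\[EF_+(0,x)\ge t(x)\Bigl(\psi(s)-\frac{\delta}{4A}\Bigr)\quad\text{if }L\le t(x)\le2L\text{ and }|y(x)-st(x)|\le1.\]
Take $s=y(v-u)/\Delta$. Choose sites $u=x_0,\dots,x_k=v$ whose consecutive levels differ by between $L$ and $2L$, and whose positions exceed that of the segment $[u,v]$ by an amount in $[0,1)$. Use the paths that pass through all the $x_i$. They satisfy the restriction on positions when $w$ is large, and $U(u,v)=\sum_iF_+(x_{i-1},x_i)$. By the last display and \eqref{mean}, $-\delta w/2\le EU(u,v)\le0$. The summands are independent and their laws belong to a fixed finite set of integrable laws. So $E|U-EU|=o(w)$ uniformly in $u$ and $v$, which proves (a).

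For (b), apply the same subdivision to the segment from $0$ to $z(N,0)$, whose slope tends to zero, with $L$ chosen large in terms of $\e$.
\end{proof}

We call $U(u,v)$ a {\sl link}. It depends only on weights at levels in $(t(u),t(v)]$.

Let $S(W,n)=\{x\in\Z^2:0\le t(x)\le n,\ |y(x)|\le W\}$ for $W\ge1$. A {\sl box} is a lattice translate of such a set. For a box $S$, a superscript $S$ indicates that only paths inside $S$ are counted; the value is $-\infty$ if there are none. Let $V(S)$ and $V_\pm(S)$ be the maxima of $F^S(u,v)$ and $F^S_\pm(u,v)$ over $u$ on the bottom level and $v$ on the top level of $S$. Let $M_\pm(S)$ be the maximum of $F^S_\pm(u,v)$ over all $u,v\in S$. Taking $u=v$ shows that $M_\pm(S)\ge0$. All these variables are integrable, and they depend only on the weights in $S$ above its bottom level.

\begin{lemma}\label{lm:select}
Let $\delta>0$. For all large $w$, the variables $V_\pm(S(W,n))/w$ are $\delta$-tame for every $n\ge0$ and every $W\in[1,8w]$.
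\end{lemma}

\begin{proof}
Use Lemma \ref{lm:link} with $\delta/2$. Put $\tau_{r,j}=r(n+\Delta)+j\Delta$ and define
\[S_{r,j}=z(\tau_{r,j},40wj)+S(W,n),\qquad p_{r,j}=z(\tau_{r+1,j},40wj+20w).\]
The variables $V_+(S_{r,j})$ are i.i.d. Choose $j_1<\dots<j_R\le N$ to maximize $\sum_rV_+(S_{r,j_r})$, and let $u_r,v_r$ be optimal endpoints in $S_{r,j_r}$.

Join $p_{0,0}$ to $u_1$ by links through $p_{0,1},\dots,p_{0,j_1-1}$. For $r<R$, join $v_r$ to $u_{r+1}$ by links through $p_{r,j_r},\dots,p_{r,j_{r+1}-1}$. Join $v_R$ to $p_{R,N}$ by links through $p_{R,j_R},\dots,p_{R,N-1}$, or by a single link if $j_R=N$. This uses $N+R\le2N$ links, each with a displacement allowed by Lemma \ref{lm:link}.

For some $r$ and $j$, each link uses only levels in $(\tau_{r,j}+n,\tau_{r+1,j}]$ and positions within $21w$ of $40wj$. So it uses none of the weights that determine the variables $V_+(S_{r,j})$ and their optimal endpoints. Conditioning on those weights and using \eqref{mean}, we get
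\[0\ge EF_+(p_{0,0},p_{R,N})\ge E\sum_{r=1}^RV_+(S_{r,j_r})-\delta wN.\qedhere\]
\end{proof}

\subsection{The characteristic length}
We fix two small numbers. The first, $p_0\in(0,1)$, is a universal constant chosen in Section \ref{sec:count}. The second, $\eta$, satisfies $0<\eta\le\min(1/10,c/48)$ and one further condition given in Lemma \ref{lm:length}. Neither depends on $w$. Call an integer $n\ge1$ {\sl short} if
\[P\{V(S(2w,s))\ge-\eta w\}\ge p_0\qquad\text{for all }0\le s<n.\]
The integer $1$ is short. In a box of short length, gains are rare even when the endpoints are free.

\begin{lemma}\label{lm:gain}
As $w\to\infty$, $J\bigl(w^{-1}M_\pm(S(2w,n))-10\eta\bigr)\to0$ uniformly over short $n$.
\end{lemma}

\begin{proof}
We first check that, for large $w$ and short $n$,
\begin{equation}\label{wait}
P\{V_+(S(2w,s))\ge-4\eta w\}\ge p_0/4\qquad\text{for }0\le s\le n.
\end{equation}
Since $F_++F_-=2F$, we have $V_+\ge2V-V_-$. Lemmas \ref{lm:select} and \ref{lm:tame}(a) give $P(V_->\eta w)\le p_0/2$. Thus $P(V_+\ge-3\eta w)\ge p_0/2$ for $s<n$. For $s=n$, extend an optimal crossing of length $n-1$ by one step inside the box. That step contributes at least $-\eta w$ with conditional probability at least $1/2$.

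Next use Lemma \ref{lm:link} with $\delta=\eta/2$, so that each link is at least $-\eta w$ with probability at least $1/2$. Let
\[S'=z(\Delta,0)+S(2w,n)\qquad\text{and}\qquad S=S(8w,n+2\Delta).\]
Fix $x\ge0$. We extend a gain of size $x$ in $S'$ to a crossing of $S$, first downward and then upward.

On the event $\{M_+(S')\ge x\}$, let $s$ be the largest integer for which there are $u,v\in S'$ with $t(u)=\Delta+s$ and $F_+^{S'}(u,v)\ge x$. Fix such a pair. The event that $s$ takes a given value, and the choice of the pair, depend only on weights above level $\Delta+s$. Take an optimal crossing of $z(0,-5w)+S(2w,s)$ and link its top endpoint to $u$. These two pieces use the levels in $(0,s]$ and $(s,s+\Delta]$, respectively. By \eqref{wait}, with conditional probability at least $p_0/8$ they contribute at least $-5\eta w$ in total.

Let $\mathcal E_s$ be the event that $F_+^S(u',v)\ge x-5\eta w$ for some $u'$ on level $0$ and some $v\in S'$ on level $\Delta+s$. We have shown that
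\[P\Bigl(\bigcup_{s=0}^n\mathcal E_s\Bigr)\ge\frac{p_0}8P\{M_+(S')\ge x\}.\]
Now let $s$ be the smallest index for which $\mathcal E_s$ occurs, and fix a corresponding $v$. This time the weights above level $\Delta+s$ are unexplored. Link $v$ to the bottom endpoint of an optimal crossing of $z(2\Delta+s,5w)+S(2w,n-s)$. All the paths used stay in $S$, and so
\begin{equation}\label{extend}
P\{V_+(S)\ge x-10\eta w\}\ge\frac{p_0^2}{64}P\{M_+(S')\ge x\}.
\end{equation}

Taking $x=0$ gives $P\{V_+(S)/w\ge-1\}\ge p_0^2/64$. Lemmas \ref{lm:select} and \ref{lm:tame}(b) then show that $J(V_+(S)/w)\to0$ uniformly over short $n$. The claim follows from \eqref{extend}.
\end{proof}

Write $M=M_+\vee M_-$. The lemma implies that, for large $w$ and all short $n$,
\begin{equation}\label{half}
P\{M(S(2w,n))\ge11\eta w\}\le1/2.
\end{equation}

\begin{lemma}\label{lm:length}
If $\eta$ is small enough, then for all large $w$ every short $n$ satisfies $n\le e^{cw/4}$.
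\end{lemma}

\begin{proof}
Let $b$ be the essential supremum of $\w_0$. If $b<\infty$, then \eqref{annealed} with $\theta=1$ gives $\Lambda(\xi)<b+H(\xi)$, because the weights are not constant. The same inequality is trivial if $b=\infty$. Hence for some large $N$ the site $z=z(N,0)$ satisfies $\rho=P\{F(0,z)\ge1\}>0$. We require $11\eta N<1$ and $11\eta\log(1/\rho)<c/4$.

Let $k=\lceil11\eta w\rceil$, so that $kN\le w$ for large $w$. Put $u_i=z(iw,0)$. For $0\le i<\fl{n/w}$, all paths from $u_i$ to $u_i+kz$ lie in $S(2w,n)$. The events $\{F(u_i,u_i+kz)\ge k\}$ are independent and each has probability at least $\rho^k$. Each implies $M\ge11\eta w$. By \eqref{half}, $(1-\rho^k)^{\fl{n/w}}\ge1/2$. Thus $n\le2w\rho^{-k}$, which is at most $e^{cw/4}$ for large $w$.
\end{proof}

From now on $n=n(w)$ is the largest short integer. Since $n+1$ is not short,
\begin{equation}\label{loss}
P\{V(S(2w,n))\ge-\eta w\}<p_0.
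\end{equation}

A path may visit the same box several times. For a translate $S$ of $S(2w,n)$ let
\[X(S)=\max\sum_i\bigl(F_*^S(u_i,v_i)-11\eta w\bigr).\]
The maximum is over all finite, possibly empty, lists of pairs in $S$ that are {\sl ordered}, meaning that $t(v_i)\le t(u_{i+1})$ for each $i$.

\begin{lemma}\label{lm:X}
$J(X(S)/w)\to0$ as $w\to\infty$.
\end{lemma}

\begin{proof}
Given $x_1,\dots,x_k>0$, the probability that some ordered list satisfies $F_*^S(u_i,v_i)>x_i$ for all $i$ is at most $\prod_iP(M>x_i)$. To see this, stop at the first level at which a pair with value greater than $x_1$ is completed. The weights above that level are unexplored, and we repeat the argument with $x_2$, and so on.

If $X(S)>s>0$, then for some $k$ there is an ordered list with $k$ positive terms, one of which exceeds $s/k$. By \eqref{half},
\[P\{X(S)>s\}\le\sum_{k\ge1}k2^{1-k}P\{M-11\eta w>s/k\}.\]
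Raise this to the power $2/3$ term by term and integrate to get
\[J(X(S)/w)\le J(M/w-11\eta)\sum_{k\ge1}k^{2}\,2^{2(1-k)/3}.\]
The right side tends to zero by Lemma \ref{lm:gain}.
\end{proof}

\subsection{Counting paths}\label{sec:count}
For a translate $S$ of $S(2w,n)$ define
\[Y(S)=X(S)+12\eta w\,\mathbf 1\{V(S)\ge-\eta w\}.\]
Since $V(S)\le M(S)\le11\eta w+X(S)$, we have
\begin{equation}\label{VY}
V(S)\le Y(S)-\eta w.
\end{equation}
By \eqref{Jprop}, \eqref{loss}, and Lemma \ref{lm:X}, $J(Y(S)/(\eta w))\le24^{4/3}p_0^{2/3}+o(1)$ as $w\to\infty$. Choose $p_0$ so that $24^{4/3}p_0^{2/3}<(60C_0)^{-4/3}$, where $C_0$ is the constant in Lemma \ref{lm:upper}. Now fix a large $w$, so that
\begin{equation}\label{JY}
J(Y(S))\le\Bigl(\frac{\eta w}{60C_0}\Bigr)^{4/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
Let $S_{r,j}=z(rn,jw)+S(2w,n)$ and $x_R=z(Rn,0)$. Cut each path from $0$ to $x_R$ into pieces as follows. A piece that starts at $u$ ends at the first later vertex $v$ for which $t(v)$ is a multiple of $n$ or $|y(v-u)|\ge w$. Call the piece {\sl final} if $t(v)$ is a multiple of $n$, and {\sl lateral} otherwise. Assign it to the box $S_{r,j}$, where $r=\fl{t(u)/n}$ and $j$ is an integer nearest to $y(u)/w$. The piece lies inside this box.

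The sequence of cut points is the {\sl skeleton} of the path. Its {\sl value} is the sum of $F^S(u,v)$ over its pieces, where $S$ is the box assigned to the piece. Then $e^{F(0,x_R)}$ is at most the sum of the exponentials of the values of all skeletons.

Consider the pieces between levels $rn$ and $(r+1)n$. If none is lateral, there is a single piece. It crosses its box from bottom to top, and \eqref{VY} applies. Suppose instead that $h\ge1$ of them are lateral. On a lateral piece $F^S\le F^S_*-cw$. So these $h+1$ pieces contribute at most
\[\sum_SX(S)+11\eta w(h+1)-cwh\le\sum_SY(S)-\eta w(h+1)-\tfrac12cwh,\]
where the sums are over the distinct boxes used, and we have used $48\eta\le c$. Hence a skeleton with $h$ lateral pieces in total has value at most
\begin{equation}\label{value}
\sum_SY(S)-\eta w(R+h)-\tfrac12cwh.
\end{equation}

The indices $(r,j)$ of consecutive pieces differ by at most $1$ in $r$ and at most $2$ in $j$. So the indices of the distinct boxes, listed in order of first use, form a polygon from the origin of length at most $3(R+h)$. The variables $Y(S_{r,j})$ with $j$ in a given residue class modulo $5$ are i.i.d. Extend each of these five families to an i.i.d.\ field on $\Z^2$. Apply Lemma \ref{lm:upper} and \eqref{JY} to each field, with $L=3\cdot2^iR$ for $0\le i\le\lceil\log_2n\rceil$. Since $R\le R+h\le Rn$, one of these values of $L$ lies in $[3(R+h),6(R+h)]$. Therefore, with probability tending to one as $R\to\infty$, every skeleton satisfies
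\begin{equation}\label{sumY}
\sum_SY(S)\le5\cdot\frac{\eta w}{60}\cdot6(R+h)=\tfrac12\eta w(R+h).
\end{equation}

Given $h$, the final and lateral pieces can be interleaved in at most $2^{R+h}$ ways. Given its starting point, a final piece has at most $2w+2$ possible endpoints, and a lateral piece has at most $2n$. By \eqref{value}, \eqref{sumY}, and Lemma \ref{lm:length}, with probability tending to one,
\[e^{F(0,x_R)}\le\bigl((4w+4)e^{-\eta w/2}\bigr)^R\sum_{h\ge0}\bigl(4ne^{-cw/2}\bigr)^h\le2e^{-R},\]
provided $w$ was chosen large enough. This contradicts Lemma \ref{lm:link}(b) with $\e=1/(2n)$. Hence $\Lambda$ is differentiable.

For $\Lambda_\infty$, replace $\log Z$ by $G$ and $\Lambda$ by $\Lambda_\infty$ throughout. Constant weights give a linear function and may again be excluded. The sum over skeletons becomes a maximum, so \eqref{value} and \eqref{sumY} directly give the contradiction $F(0,x_R)\le-\eta wR/2$. Lemma \ref{lm:length} is then needed only to know that a largest short integer exists. If $\Lambda_\infty(\xi)<b$, where $b$ is the essential supremum of $\w_0$, its proof applies with $H$ omitted. If $\Lambda_\infty(\xi)=b$, then
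\[V(S(2w,s))\le4|\ell|w+\sum_{i=1}^s\max\{\w_x-b:t(x)=i,\ |y(x)|\le2w\}.\]
The summands are independent and nonpositive, and for some $\e>0$ each is less than $-\e$ with probability at least $\e$. So the right side tends to $-\infty$ as $s\to\infty$, and large integers are not short.
\end{proof}

\section{Proof of Theorem \ref{thm:class} and Corollary \ref{cor:main}}\label{sec:class}

Let $\P$ be a corrector distribution and $\cI$ the $\sigma$-algebra of events invariant under all shifts. Define the random vector
\[\bfm=\bigl(\E[B(0,e_1)\,|\,\cI],\ \E[B(0,e_2)\,|\,\cI]\bigr).\]
The cocycle property gives $\E[B(0,x)\,|\,\cI]=\bfm\cdot x$. By \eqref{corr},
\begin{equation}\label{rec}
e^{B(0,x)}=e^{\w_x}\bigl(e^{B(0,x-e_1)}+e^{B(0,x-e_2)}\bigr).
\end{equation}
Thus $B(x-e_i,x)>\w_x$, and induction gives $B(0,x)\ge\log Z_{0,x}$ for $x\ge0$. Since $\P_0$ is ergodic, the conditional mean given $\cI$ of an integrable function of the weights is constant. It follows that almost surely
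\begin{equation}\label{dom}
\bfm\cdot e_i>\mu\qquad\text{and}\qquad\bfm\cdot\zeta\ge\Lambda(\zeta)\quad\text{for all }\zeta\in(0,\infty)^2.
\end{equation}
By Lemma \ref{lm:finite}, there is therefore no corrector distribution when $J(\w_0)=\infty$. Assume from now on that $J(\w_0)<\infty$.

Suppose $\bfm_\P\cdot\xi\le\Lambda(\xi)$. Then \eqref{dom} forces $\bfm\cdot\xi=\Lambda(\xi)$ almost surely, so $\bfm$ is a supergradient of $\Lambda$ at $\xi$. By Theorem \ref{thm:diff},
\begin{equation}\label{rigid}
\bfm_\P\cdot\xi\le\Lambda(\xi)\quad\text{implies}\quad\bfm=\nabla\Lambda(\xi)\ \text{ almost surely.}
\end{equation}

The construction in the next lemma is the averaging method of \cite{DH}, used for polymers in \cite{JR2,GJR}. We repeat it because our moment assumption is weaker.

\begin{lemma}\label{lm:exist}
For each $\xi\in(0,\infty)^2$ there is a future-independent corrector distribution under which $\bfm=\nabla\Lambda(\xi)$ almost surely.
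\end{lemma}

\begin{proof}
Let $-u$ be uniform on $\fl{N\xi}+\{1,\dots,\fl{\e N}\}^2$ and independent of the weights. Put $B^u(x,y)=\log Z_{u,y}-\log Z_{u,x}$ for $x,y\ge u$, and $B^u(x,y)=0$ otherwise. The mean of $B^u(-e_i,0)$ is an average of increments $f(x)-f(x-e_i)$, which telescopes. By \eqref{unif}, as $N\to\infty$ it converges to the average of $\partial_i\Lambda$ over $\xi+[0,\e]^2$. So we can choose a sequence with $\e\to0$ and $\e N\to\infty$ along which these means converge to $\partial_i\Lambda(\xi)$.

Along this sequence, \eqref{corr} eventually holds at any fixed sites, and a fixed shift changes the law of $(\w,B^u)$ by $o(1)$ in total variation. Since $B^u(-e_i,0)\ge\w_0$, the laws are tight. Let $\P$ be a limit point. It is shift-invariant, has marginal $\P_0$, and satisfies \eqref{corr}. For $x,y\le v$, the variable $B^u(x,y)$ is a function of $u$ and $\{\w_z:z\le v\}$. Hence future-independence holds before the limit, and it passes to $\P$. Fatou's lemma, applied to $B^u(-e_i,0)-\w_0\ge0$, shows that $B$ is integrable and that $\bfm_\P\le\nabla\Lambda(\xi)$ coordinatewise. Since $\nabla\Lambda(\xi)\cdot\xi=\Lambda(\xi)$, the claim follows from \eqref{rigid}.
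\end{proof}

Uniqueness comes from an $L^1$ contraction, in the spirit of \cite{Lig,Cha,JR}. We apply it to a single lattice square, where it needs no independence.

\begin{lemma}\label{lm:unique}
Let $(\w,B,B')$ be jointly stationary, with invariant $\sigma$-algebra $\cI$. Suppose $B$ and $B'$ are integrable and both satisfy \eqref{corr}. If $\E[B(0,e_1)-B'(0,e_1)\,|\,\cI]=0$, then $B=B'$ almost surely.
\end{lemma}

\begin{proof}
Let $d(x)=B(0,x)-B'(0,x)$. By \eqref{rec}, $e^{d(x)}$ is a convex combination of $e^{d(x-e_1)}$ and $e^{d(x-e_2)}$, with the positive coefficients $e^{\w_x-B'(x-e_i,x)}$. Therefore the stationary fields
\[a(x)=d(x)-d(x-e_1)\qquad\text{and}\qquad b(x)=d(x-e_2)-d(x)\]
have a common sign $\sigma(x)\in\{-1,0,1\}$. Also $a(x)+b(x)=a(x-e_2)+b(x-e_1)$. Thus
\[|a(x)|+|b(x)|=|a(x-e_2)+b(x-e_1)|\le|a(x-e_2)|+|b(x-e_1)|.\]
The two ends have the same expectation, so equality holds almost surely. This means that $\sigma(x-e_1)\sigma(x-e_2)\ge0$. Consequently, $\sigma(x-e_i)\ne0$ implies $\sigma(x)=\sigma(x-e_i)$.

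By stationarity, the events $\{\sigma(0)=1\}$ and $\{\sigma(0)=-1\}$ are then invariant up to null sets. Since $\E[a(0)\,|\,\cI]=0$, both have probability zero. Hence $d$ is constant, and $d(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
The case $J(\w_0)=\infty$ was settled above. The function $s\mapsto\partial_1\Lambda(s,1)$ is continuous and nonincreasing. It exceeds $\mu$ by Lemma \ref{lm:exist} and \eqref{dom}. As $s\downarrow0$ we have $\Lambda(s,1)\to\mu$ by Lemma \ref{lm:finite}, while $(\Lambda(s,1)-\mu)/s\to\infty$ by \eqref{jensen}. So the derivative tends to infinity. As $s\to\infty$, symmetry gives $\Lambda(s,1)/s=\Lambda(1/s,1)\to\mu$, so the derivative tends to $\mu$. Its range is therefore $(\mu,\infty)$. For each $\alpha>\mu$, Lemma \ref{lm:exist} now provides a future-independent corrector distribution $\P^\alpha$ with $\bfm\cdot e_1=\alpha$ almost surely. This proves (a).

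Let $\P'$ be any corrector distribution with $\bfm\cdot e_1=\alpha$ almost surely. Sample $B$ from $\P^\alpha$ and $B'$ from $\P'$, conditionally independently given the same weights. This coupling is stationary. By the ergodic theorem, the spatial averages of $B(x,x+e_1)$ and $B'(x,x+e_1)$ both converge to $\alpha$. So Lemma \ref{lm:unique} applies and gives $B=B'$. Thus $\P'=\P^\alpha$. Taking $\P'=\P^\alpha$ shows that the conditional law of $B$ given the weights is a point mass. Hence $\P^\alpha$ is a factor of $\P_0$ and inherits its mixing. This proves (b).

Finally, decompose an arbitrary corrector distribution into components that are ergodic under the group of shifts. Since $\P_0$ is ergodic, almost every component is a corrector distribution. Its vector $\bfm$ is constant, so by \eqref{dom} and the previous paragraph it equals $\P^\alpha$ with $\alpha=\bfm\cdot e_1$. This gives the representation in (c). The measure $\nu$ is unique because it must be the law of the spatial average of $B(x,x+e_1)$. Future-independence passes to mixtures because the weights have the same law under every $\P^\alpha$.
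\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If (i) holds, then $\P$ is ergodic under the group of shifts, and so $\P=\P^\alpha$ for some $\alpha$. If (iii) holds, then \eqref{rigid} shows that $\bfm$ is constant, and again $\P=\P^\alpha$, with $\alpha=\bfm_\P\cdot e_1$. Each $\P^\alpha$ satisfies (iii) by construction and (ii) by Theorem \ref{thm:class}(b), and (ii) implies (i). This proves the equivalence and the first assertion for $i=1$. Together with Lemma \ref{lm:exist}, it also proves the second assertion. Reflection across the diagonal gives the first assertion for $i=2$.
\end{proof}

\end{document}
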